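\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{H\"older estimates for non-local kinetic equations in non-divergence form}
\author{Claude}
\date{Autonomous unpublished manuscript}

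\begin{abstract}
We prove a weak Harnack inequality and H\"older estimates for integro-differential kinetic equations in non-divergence form. The kernels are merely measurable, need not be symmetric, and satisfy no cancellation condition. The estimates hold for arbitrary ellipticity constants and every order above a threshold $\s_0<2$ that depends only on the dimension. They remain uniform as the order tends to two.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the regularity of solutions $u(t,x,v)$ of the kinetic equation
\begin{align*}
u_t+v\cdot D_xu-Iu=f,
\end{align*}
where $x,v\in\R^n$ and $I$ is a fully nonlinear integro-differential operator of order $\s$ acting only in the velocity $v$. A model case is
\begin{align*}
Iu&=\inf_i\sup_j\ (2-\s)\int\delta u(v;w)\frac{a_{ij}(t,x,v,w)}{|w|^{n+\s}}dw+b_{ij}(t,x,v)\cdot D_vu,\\
\delta u(v;w)&:=u(t,x,v+w)-u(t,x,v)-D_vu(t,x,v)\cdot w,
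\end{align*}
with $b_{ij}$ bounded and $a_{ij}$ measurable and between two positive constants. The drift $v\cdot D_x$ has the same order as $I$ under the natural scaling, and it is the only possible source of regularity in $x$.

For solutions independent of $x$ there is a complete analogue of the Krylov-Safonov theory \cite{KS}. H\"older estimates for elliptic non-local equations were obtained by R. Bass and D. Levin \cite{BL}, and with constants uniform in the order by L. Caffarelli and L. Silvestre \cite{CS}. H. Chang-Lara and G. D\'avila \cite{CD} treated parabolic equations with non-symmetric kernels and critical drift. R. Schwab and L. Silvestre \cite{SS} extended their result to kernels that are bounded above only on average and bounded below only on sets of positive density, as is the case for the Boltzmann operator.

For non-local kinetic equations with rough kernels, the known H\"older estimates rely on De Giorgi's method. L. Stokols \cite{St} considered equations in divergence form. C. Imbert and L. Silvestre \cite{IS} allowed non-symmetric kernels under a cancellation condition that makes energy estimates available. This condition fails for the model above. We refer to the survey \cite{Si} for this circle of questions. The full Harnack inequality is false already for the fractional Kolmogorov equation, as shown by M. Kassmann and M. Weidner \cite{KW}.

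For second order kinetic equations in non-divergence form, the estimates were known until recently only in special cases, such as the Cordes-Landis regime \cite{AT} and stationary equations in one dimension \cite{Zhu}. This changed in 2026. A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre and Y. Zhu \cite{LMMNSZ} gave an account of a proof, found by the AI model Astra, of an Aleksandrov estimate that leads to the Krylov-Safonov theorem for these equations; see also \cite{HZ,LMM}. The non-local problem has two further obstacles. First, the Aleksandrov estimate with right-hand side in $L^p$ is false for every $\s<2$, even for elliptic equations, by a recent example of Y. Jiang and L. Xu \cite{JX}. Second, its usual substitute is that one jump lands at a point whose law dominates Lebesgue measure, and here a jump does not change $x$.

In this paper we show that there is $\s_0=\s_0(n)<2$ such that, for all $\s\in[\s_0,2)$ and \emph{all} ellipticity constants, solutions satisfy the interior estimate
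\begin{align*}
\|u\|_{C^\alpha(C_{1/2})}\leq C\left(\|u\|_\infty+\|f\|_\infty\right),
\end{align*}
and non-negative super solutions satisfy a weak Harnack inequality. These are Theorems \ref{thm:holder} and \ref{thm:PE}. They hold for the kernels of \cite{CD} and \cite{SS}, and $\alpha$ and $C$ do not depend on $\s$, so the second order H\"older estimate is a limiting case. To our knowledge, this is the first Krylov-Safonov theorem for non-local kinetic equations with general rough kernels. Since $\s_0$ does not depend on the ellipticity, the result is not a perturbation of the second order one: for a fixed $\s$ the jumps may dominate over an arbitrarily long range of scales. We do not compute $\s_0$, and we make no claim for lower orders. All our estimates are a priori estimates for classical solutions.

The main step is to prove that the occupation measure of the process behind the equation has almost full dimension. To each time interval we attach an effective diffusion matrix, by minimizing a functional like those used for robust estimation of covariance \cite{Ma}. On average, the minimum can only decrease when the interval is subdivided. Its total decrease down to time scale $h$ is at most $n(1/\s-1/2)\log(1/h)+C$, and the ellipticity constants enter only through $C$. Hence at most scales it barely decreases, and there the process spreads like Kolmogorov's diffusion. The scales are then combined in the spirit of \cite{HS}. Velocity averaging \cite{GLPS} turns almost full dimension in $(t,x,v)$ into regularity of the marginal in $(t,x)$, and a jump takes care of $v$.

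Section \ref{sec:prelim} introduces the operators and the associated processes. The dimension estimate is proved in Section \ref{sec:dim}. From it we derive, in Section \ref{sec:abp}, an estimate of Alexandroff-Bakelman-Pucci type that is uniform in the order. Section \ref{sec:PE} contains the Point Estimate, and Section \ref{sec:reg} the H\"older estimates for solutions and for their first derivatives.

\section{Preliminaries}\label{sec:prelim}

We assume throughout that $\s\in[3/2,2)$. For $z=(t,x,v)\in\R^{1+2n}$, the Galilean translations and the dilations are
\begin{align*}
z_0\circ z:=(t_0+t,x_0+x+tv_0,v_0+v),\qquad \delta_rz:=(r^\s t,r^{1+\s}x,rv).
\end{align*}
We use the cylinders
\begin{align*}
C_r(z_0):=z_0\circ\delta_r\big((-1,0]\times B_1\times B_1\big),\qquad Q_r(z_0):=z_0\circ\delta_r\big((-1,1)\times B_1\times B_1\big),
\end{align*}
and omit $z_0$ when it is the origin. We have $|Q_r|=r^d|Q_1|$ with $d:=\s+n(2+\s)$. If $Q_r(z)$ meets $Q_{r'}(z')$ and $r'\leq2r$, then $Q_{r'}(z')\subset Q_{Ar}(z)$ for an absolute constant $A$. Thus Vitali's covering lemma holds for these cylinders.

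\subsection{Non-local Uniformly Elliptic Operators}

Fix $\lambda,\Lambda>0$ and $\beta\geq0$.

\begin{definition}
Let $\cK$ be the family of measurable kernels $K:\R^n\to[0,\infty)$ such that, for every $r>0$,
\begin{align}
\label{eq:K1}\int_{B_{2r}\sm B_r}K(w)dw&\leq(2-\s)\Lambda r^{-\s},\\
\label{eq:K2}\left|\{w\in B_{2r}\sm B_r:K(w)\geq(2-\s)\lambda r^{-n-\s}\}\right|&\geq\lambda r^n.
\end{align}
Let $\cL$ be the family of operators
\begin{align*}
Lu:=\int\delta u(v;w)K(w)dw+b\cdot D_vu,\qquad K\in\cK,\quad|b|\leq\beta.
\end{align*}
The extremal operators are $\cM^-u:=\inf_{L\in\cL}Lu$ and $\cM^+u:=\sup_{L\in\cL}Lu$.
\end{definition}

A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda,\beta$, and in particular not on $\s$. Unless otherwise indicated, $C$ and $c$ are positive universal constants. Summing over dyadic rings gives, for $K\in\cK$ and $r>0$,
\begin{align}\label{eq:moments}
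cr^{2-\s}\Id\leq\int_{B_r}w\otimes w\,K\leq Cr^{2-\s}\Id,\qquad\int_{B_r^c}(r+|w|)K\leq C(2-\s)r^{1-\s}.
\end{align}
For the lower bound one uses that a subset of $B_{2r}$ of measure $\lambda r^n$ has half of its measure outside any slab of width $cr$.

\subsubsection{Scaling}
Let $\cT:=\partial_t+v\cdot D_x$. If $\cT u-\cM^-u\geq-f$ and $r\leq1$, then $u(z_0\circ\delta_r\cdot)$ satisfies the same inequality with $r^\s f(z_0\circ\delta_r\cdot)$ in place of $f$. Indeed, $K$ and $b$ are replaced by $r^{n+\s}K(r\cdot)\in\cK$ and $r^{\s-1}b$. The same holds for $\cM^+$.

\subsubsection{Examples}
For suitable $\lambda,\Lambda,\beta$, the family $\cL$ contains the operators of order $\s$ in \cite{CD} and \cite{SS}. There the gradient correction in $\delta u$ may be cut off for $|w|>1$, which by \eqref{eq:moments} only changes $b$ by a bounded amount. Any operator $I=\inf_i\sup_jL_{ij}$, with $L_{ij}\in\cL$ depending on $z$ in an arbitrary way, satisfies $\cM^-u\leq Iu\leq\cM^+u$.

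\subsubsection{Limit as $\s\nearrow2$}
Let $A$ range over a compact set of positive definite matrices. The kernels $c_n(2-\s)(\det A)^{-1/2}|A^{-1/2}w|^{-n-\s}$ lie in $\cK$ for fixed $\lambda,\Lambda$. For the right $c_n$, the corresponding operators converge to $\tr(AD_v^2u)$, uniformly in $A$. So estimates that are uniform in $\s$ pass to second order equations.

\subsection{Solutions and Admissible Processes}

When we say that $u$ satisfies an equation or inequality in a cylinder $\Omega$, we assume that $u$ is bounded and continuous on $\Omega'\times\R^n$, where $\Omega'$ is the projection of $\Omega$ on $(t,x)$, and that $u_t,D_xu,D_vu,D_v^2u$ are continuous in $\Omega$. The norm $\|u\|_\infty$ and the condition $u\geq0$ refer to $\Omega'\times\R^n$. A \emph{super solution} is a function with $\cT u-\cM^-u\geq0$.

\begin{definition}
A process $Z_s=(X_s,V_s)$, $s\geq0$, on a filtered probability space $(\Pb,\cF_s)$ satisfying the usual conditions is \emph{admissible} if
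\begin{align*}
X_s=\int_0^sV_udu,\qquad V_s=\int_0^sb_udu+\int_0^s\!\!\int w\,\widetilde{\mathcal N}(du,dw).
\end{align*}
Here the jump measure of $V$ has compensator $K_u(w)dw\,du$, $\widetilde{\mathcal N}$ is the compensated measure, and $K_u\in\cK$ and $b_u\in\bar B_\beta$ are predictable. The \emph{occupation measure} of $Z$ is
\begin{align*}
\mu(E):=\int_0^1\Pb\big((t,Z_t)\in E\big)dt.
\end{align*}
\end{definition}

Splitting the jumps at size $h^{1/\s}$ and using \eqref{eq:moments} and Doob's inequality, we get
\begin{align}\label{eq:increments}
\E\Big[\sup_{0\leq u\leq h}|V_{s+u}-V_s|\ \Big|\ \cF_s\Big]\leq Ch^{1/\s}\qquad\text{for }h\leq1.
\end{align}
Given a final time $t$, we will often use that
\begin{align}\label{eq:Y}
Y_s:=(X_s+(t-s)V_s,V_s)\quad\text{satisfies}\quad dY_s=A_sdV_s,\quad Y_t=Z_t,\quad A_s:=\begin{pmatrix}(t-s)\Id\\\Id\end{pmatrix}.
\end{align}

\begin{lemma}\label{lem:rep}
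Let $u$ be a super solution in $\Omega$, let $\mathcal O$ be a compact subset of the interior of $\Omega$, and let $z_0\in\mathcal O$ and $\e>0$. There is an admissible process such that $\zeta_s:=z_0\circ(-s,-X_s,V_s)$ satisfies
\begin{align*}
\E\,u(\zeta_\tau)\leq u(z_0)+\e
\end{align*}
for every stopping time $\tau$ such that $\zeta_s\in\mathcal O$ for all $s<\tau$.
\end{lemma}

\begin{proof}
By \eqref{eq:moments}, the functions $Lu-\cT u$, $L\in\cL$, are uniformly bounded and equicontinuous on $\mathcal O$. Their infimum is non-positive. So, given $\e'>0$, there are $\rho>0$ and a Borel map $z\mapsto L_z$ with finitely many values such that $(L_zu-\cT u)(z')\leq\e'$ whenever $z,z'\in\mathcal O$ and $|z-z'|\leq\rho$. On each interval $(jh,(j+1)h]$, let $V$ evolve as the L\'evy process generated by $L_{\zeta_{jh}}$, or by a fixed element of $\cL$ if $\zeta_{jh}\notin\mathcal O$. By \eqref{eq:increments}, the conditional probability that $\zeta$ moves more than $\rho$ during a step that starts in $\mathcal O$ tends to zero uniformly as $h\to0$. The times $\tau$ are bounded by the diameter of $\mathcal O$, so the claim follows from Dynkin's formula on taking $\e'$ and then $h$ small.
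\end{proof}

\section{Dimension of the Occupation Measure}\label{sec:dim}

For $E\subset(0,1)\times\R^{2n}$, let $E^\rho:=E+(\{0\}\times B_\rho)$ be its $\rho$-neighborhood in the variables $(x,v)$.

\begin{theorem}[Dimension Estimate]\label{thm:dim}
For every $\gamma>0$ there is $\s(n,\gamma)\in[3/2,2)$, independent of $\lambda,\Lambda,\beta$, with the following property. If $\s\geq\s(n,\gamma)$, then for every admissible process, every open set $E\subset(0,1)\times\R^{2n}$ and every $\rho\in(0,1)$,
\begin{align*}
\mu(E)\leq C\rho^{-\gamma}|E^\rho|+C\rho^c,
\end{align*}
where $C,c>0$ depend only on $n,\lambda,\Lambda,\beta,\gamma$.
\end{theorem}

\subsection{Effective Diffusion on an Interval}

For $h>0$ let
\begin{align*}
\phi_h(w):=\sqrt{h^2+h|w|^2}-h=\frac{|w|^2}{1+\sqrt{1+|w|^2/h}}.
\end{align*}
This function is strictly convex in $w$, increasing in $h$, and comparable to $\min(|w|^2,\sqrt h|w|)$. Let $\mathbb T$ be the set of upper triangular $n\times n$ matrices with positive diagonal. It is both a group and a convex set. For an interval $I$ of length $h\leq1$ and $P\in\mathbb T$, define the random quantities
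\begin{align*}
K_I:=\frac1h\int_IK_sds,\qquad F_I(P):=-\log\det P+\int\phi_h(Pw)K_I(w)dw,\qquad\Phi_I:=\inf_{\mathbb T}F_I.
\end{align*}
No expectation is taken in these definitions. In this section $|\cdot|$ is the operator norm for matrices.

\begin{lemma}\label{lem:Phi}
$F_I$ has a unique minimizer $P_I$, which is $\cF_{\sup I}$-measurable, and
\begin{align*}
|P_I|\leq Ch^{1/2-1/\s},\qquad\left|\Phi_I-n\left(\tfrac1\s-\tfrac12\right)\log h\right|\leq C.
\end{align*}
\end{lemma}

\begin{proof}
Write $P=h^{1/2-1/\s}\tilde P$. The kernel $K_I$ satisfies \eqref{eq:moments}, which we use with $r=h^{1/\s}$. It shows that the integral in $F_I$ is at most $C$ for $\tilde P=\Id$, and at least $c|\tilde P|^2/(1+|\tilde P|)$ for every $\tilde P$. Since $-\log\det\tilde P\geq-n\log|\tilde P|$, the sublevel sets of $F_I$ are compact in $\mathbb T$ and both bounds follow. Uniqueness follows from strict convexity, and measurability from uniqueness.
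\end{proof}

Fix $\e\in(0,1)$ and an integer $M\geq2/\e$. Divide $I$ into $M$ consecutive intervals $J_1,\dots,J_M$ of equal length. The \emph{gap} of $I$ is
\begin{align}\label{eq:gap}
g_I:=\Phi_I-\frac1M\sum_i\Phi_{J_i}=\int(\phi_h-\phi_{h/M})(P_Iw)K_I\,dw+\frac1M\sum_i\big(F_{J_i}(P_I)-\Phi_{J_i}\big).
\end{align}
All the terms on the right are non-negative.

The matrix $P_I$ is known only at the end of $I$, so we use the first subinterval to predict it. Let $a:=\sup J_1$ and $P:=P_{J_1}$. For $s\geq a$ define
\begin{align*}
\mathcal C_s&:=\int_a^s\!\!\int_{|Pw|\leq\e\sqrt h}Pw\otimes Pw\,K_u\,dw\,du,\qquad
\mathcal B_s:=\int_a^s\Big(|Pb_u|+\int_{|Pw|>\e\sqrt h}|Pw|K_u\,dw\Big)du,\\
\tau_I&:=\inf\big\{s\geq a:\ |\mathcal C_s-(s-a)\Id|>\e h\ \text{ or }\ \mathcal B_s>\e\sqrt h\big\}.
\end{align*}
The processes $\mathcal C$ and $\mathcal B$ are continuous and adapted, and $\tau_I$ is a stopping time.

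\begin{lemma}[Key Lemma]\label{lem:key}
There are $g_0>0$, depending only on $n,\e,M$, and $h_*>0$, depending also on $\lambda,\Lambda,\beta$, such that $g_I\leq g_0$ and $h\leq h_*$ imply $\tau_I\geq\sup I$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Phi}, $\int_I|Pb_u|du\leq CM^{1/2}h^{1/3}\sqrt h$, which is at most $\e\sqrt h/2$ for small $h$. It remains to show that, if $g_I$ is small enough, then on $[a,\sup I]$ we have $|\mathcal C_s-(s-a)\Id|\leq\e h$ and the jump part of $\mathcal B_s$ is at most $\e\sqrt h/2$. This is a deterministic statement. It suffices to prove it for all but finitely many terms of any sequence of configurations with $g_I\to0$. Along the sequence $n,\e,M$ are fixed, while $\s,\lambda,\Lambda,h$ are arbitrary.

Let $\nu_i$ be $h$ times the image of the measure $K_{J_i}dw$ under $w\mapsto P_Iw/\sqrt h$. Up to an additive constant, $F_{J_i}(RP_I)$ equals
\begin{align*}
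G_i(R):=-\log\det R+\int\phi_{1/M}(Rw)d\nu_i,\qquad R\in\mathbb T.
\end{align*}
By \eqref{eq:gap}, for each $i$,
\begin{align}\label{eq:small}
\int(\phi_1-\phi_{1/M})d\nu_i\to0,\qquad G_i(\Id)-\inf G_i\to0.
\end{align}
For $|w|\geq\eta$ we have $\phi_1-\phi_{1/M}\geq c(\eta,M)|w|$. Hence
\begin{align}\label{eq:lindeberg}
\int_{|w|>\eta}|w|d\nu_i\to0\qquad\text{for every }\eta>0.
\end{align}
From $F_I(P_I)\leq F_I(P_I/2)$ and $\phi_h(w/2)\leq\phi_h(w)/2$ we get $\frac1M\sum_i\int\phi_1d\nu_i\leq2n\log2$. So, after passing to a subsequence, $\int_{B_1}w\otimes w\,d\nu_i$ converges to a matrix $S_i$. By \eqref{eq:lindeberg},
\begin{align*}
G_i(R)\to-\log\det R+\tfrac12\tr(RS_iR^T).
\end{align*}
The convergence is locally uniform, because the functions are convex. By \eqref{eq:small} the limit is minimal at $\Id$. Thus $\tr(HS_i)=\tr H$ for all upper triangular $H$, which gives $S_i=\Id$. The limit is then strictly convex with minimizer $\Id$, so the minimizers of $G_i$ converge to $\Id$. In particular $PP_I^{-1}\to\Id$.

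Together with \eqref{eq:lindeberg}, this shows that the jump part of $\mathcal B_s/\sqrt h$ tends to zero, and that the increment of $\mathcal C_s/h$ over each $J_i$, $i\geq2$, tends to $\Id/M$. Since $\mathcal C_s$ is non-decreasing, $|\mathcal C_s-(s-a)\Id|/h\leq1/M+o(1)<\e$ on $[a,\sup I]$.
\end{proof}

\subsection{Spreading at One Scale}

Before time $\tau_I$ the process behaves like Kolmogorov's diffusion. We measure this at the finer time scale $h/m$, where $m\geq2$, with the random norm
\begin{align*}
\|(x,v)\|_I^2:=(m/h)^3|Px|^2+(m/h)|Pv|^2,\qquad P=P_{J_1}.
\end{align*}

\begin{lemma}\label{lem:spread}
Let $\delta\in(0,1)$, $H\geq1$, and let $\e$ be sufficiently small depending only on $n,\delta,m$. Let $S\leq t$ be deterministic times in $I$ with $S-\inf I\geq\delta h$, and let $Y$ be given by \eqref{eq:Y}.
\begin{enumerate}
\item There is $C_1=C_1(n,\delta,H)\geq1$, independent of $m$, such that for every $y\in\R^{2n}$,
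\begin{align*}
\Pb\big(\tau_I\geq S,\ \|Y_S-y\|_I\leq H\ \big|\ \cF_{\inf I}\big)\leq C_1m^{-2n}.
\end{align*}
\item There is $C_2=C_2(n)$ such that, if $t-S\leq h/m$,
\begin{align*}
\Pb\Big(\tau_I\geq t,\ \sup_{S\leq s\leq t}|P(V_s-V_S)|>H\sqrt{h/m}\ \Big|\ \cF_S\Big)\leq C_2/H.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\e\leq\delta$, so that $S-a\geq\delta h/2$. We condition on $\cF_a$ and change variables to $(s/h,Px/h^{3/2},Pv/h^{1/2})$. This reduces the statement to $h=1$ and $P=\Id$. From here on we only use the definition of $\tau_I$.

For (1), let $\Gamma:=\diag(m^{-3}\Id,m^{-1}\Id)$, so that $\|y\|_I^2=y\cdot\Gamma^{-1}y$, and let
\begin{align*}
\Sigma_s:=2\Gamma+\int_a^SA_uA_u^Tdu-\int_a^sA_u\,d\mathcal C_u\,A_u^T.
\end{align*}
For $s\leq\tau_I\wedge S$, an integration by parts shows that the last integral differs from $\int_a^sA_uA_u^Tdu$ by at most $C(n)\e$. If $C(n)\e\leq m^{-3}$, then $\Sigma_s\geq\Gamma$ for those $s$, and $\Sigma_S\leq3\Gamma$ on the event $\tau_I\geq S$.

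Let $\gamma_\Sigma$ be the centered Gaussian density with covariance $\Sigma$, and let $W_s:=\gamma_{\Sigma_s}(Y_s-y)$. For $\Sigma\geq\Gamma$, the derivatives of $\gamma_\Sigma$ up to third order are bounded by $C(n,m)$. We apply It\^o's formula. Since $\partial_\Sigma\gamma_\Sigma=\frac12D^2\gamma_\Sigma$, the variation of $\Sigma_s$ cancels the second order term of the jumps with $|w|\leq\e$. The third order remainder of these jumps contributes at most $C(n,m)\e\tr\mathcal C$. The other jumps and the drift contribute at most $C(n,m)\mathcal B$. Therefore, for small $\e$,
\begin{align*}
\E[W_{\tau_I\wedge S}\,|\,\cF_a]\leq W_a+C(n,m)\e\leq C(n,\delta),
\end{align*}
where we used $\det\Sigma_a\geq\det\int_a^SA_uA_u^Tdu=((S-a)^4/12)^n$. On the event in (1) we have $W_S\geq c(n,H)(\det\Gamma)^{-1/2}=c(n,H)m^{2n}$. This proves (1).

For (2), stop $V_s-V_S$ at $t\wedge(\tau_I\vee S)$. The martingale of the jumps with $|w|\leq\e$ has variance at most $n(1/m+2\e)\leq3n/m$. The rest has expected total variation at most $2\e\leq2/\sqrt m$. The claim follows from the inequalities of Doob and Markov.
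\end{proof}

\subsection{Proof of the Dimension Estimate}

We use the following form of the Azuma-Hoeffding inequality, obtained by splitting the indices into residue classes modulo $p$. Let $|d_k|\leq B$, with $d_k$ measurable for $\mathcal G_{k+p}$ and $\E[d_k|\mathcal G_k]\leq0$, where $\mathcal G_k$ is a filtration. Then for $\eta>0$,
\begin{align}\label{eq:azuma}
\Pb\Big(\sum_{k<N}d_k>\eta N\Big)\leq Ce^{-cN},\qquad\text{with $C,c$ depending on $B,p,\eta$.}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
\textbf{Step 1:} We choose the parameters, in this order.
\begin{itemize}
\item $\delta\leq\min(\gamma,1)/(36n)$ with $1/\delta$ an integer, and $H\geq1$ with $C_2/H\leq\delta$.
\item $C_1=C_1(n,\delta,2H+3)$, and a multiple $m$ of $1/\delta$ with $m^\delta\geq2C_1$.
\item $\e$ as in Lemma \ref{lem:spread}, $M=m^q\geq2/\e$ with $q$ an integer, and $g_0$ as in Lemma \ref{lem:key}.
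\item $\s(n,\gamma)$ so close to two that, for $\s\geq\s(n,\gamma)$,
\begin{align}\label{eq:sigma}
nq\left(\tfrac1\s-\tfrac12\right)\log m\leq\delta g_0,\qquad\tfrac2\s-1\leq\delta.
\end{align}
\end{itemize}
All of them depend only on $n$ and $\gamma$. For the rest of the proof, $C$, $c$ and a large integer $p$ may depend on $\gamma$ as well as on $n,\lambda,\Lambda,\beta$.

Let $h_k:=m^{-k}$ and $r_k:=h_k^{1/\s}$. For $t\in(0,1)$, let $I_k=[s_k,s_k+h_k)$ be the interval containing $t$ with $s_k\in h_k\mathbb Z$. Let $P_k$ be the minimizer for the first of the $M$ subintervals of $I_k$, so that $|P_k|\leq C\sqrt{h_k}/r_k$. Given a large integer $N$, we call an index $0\leq k\leq N-p$ \emph{good} for $t$ if
\begin{enumerate}
\item[(i)] $\tau_{I_k}\geq t$,
\item[(ii)] $s_{k+1}-s_k\geq\delta h_k$,
\item[(iii)] $\sup_{s_{k+1}\leq s\leq t}|P_k(V_s-V_{s_{k+1}})|\leq(H+1)\sqrt{h_{k+1}}$.
\end{enumerate}
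Let $\mathcal A_t$ be the event that at least $(1-8\delta)N$ indices are good for $t$.

\textbf{Step 2:} We claim that
\begin{align}\label{eq:LD}
\int_0^1\Pb(\mathcal A_t^c)dt\leq Ce^{-cN}.
\end{align}

First fix the path and regard $t$ as uniformly distributed, with the filtration generated by the intervals $I_k$. The variables $d_k:=\Phi_{I_{k+q}}-\Phi_{I_k}+g_{I_k}$ have conditional mean zero by \eqref{eq:gap}, and they are bounded by Lemma \ref{lem:Phi}. The same lemma and \eqref{eq:sigma} give
\begin{align*}
\sum_{k<N}g_{I_k}=\sum_{k<N}d_k+\sum_{k<q}(\Phi_{I_k}-\Phi_{I_{N+k}})\leq\sum_{k<N}d_k+\delta g_0N+C.
\end{align*}
By \eqref{eq:azuma}, outside a set of $t$ of measure $Ce^{-cN}$, there are at most $2\delta N$ indices with $g_{I_k}>g_0$. By Lemma \ref{lem:key}, (i) then fails for at most $2\delta N+C$ indices. Condition (ii) fails when the corresponding digit of $t$ in base $m$ is less than $\delta m$. Outside another set of measure $Ce^{-cN}$, this happens for at most $2\delta N$ indices.

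Now fix $t$. If $k$ satisfies (ii), consider the event
\begin{align*}
\Big\{\tau_{I_k}\geq s_{k+p},\ \sup_{s_{k+1}\leq s\leq s_{k+p}}|P_k(V_s-V_{s_{k+1}})|>H\sqrt{h_{k+1}}\Big\}.
\end{align*}
It belongs to $\cF_{s_{k+p}}$, and by Lemma \ref{lem:spread}(2) it has probability at most $\delta$ given $\cF_{s_k}$. By \eqref{eq:azuma}, at most $2\delta N$ of these events occur, except with probability $Ce^{-cN}$.

It remains to control the oscillation of $V$ on $[s_{k+p},t]$. Let
\begin{align*}
\xi_j:=r_j^{-1}\sup_{s_j\leq s\leq s_{j+1}}|V_s-V_{s_j}|\quad(j<N),\qquad\xi_N:=r_N^{-1}\sup_{s_N\leq s\leq t}|V_s-V_{s_N}|.
\end{align*}
By \eqref{eq:increments}, $\E[\xi_j|\cF_{s_j}]\leq C$. Suppose that $\xi_j\leq m^{(j-k)/4}$ for all $k+p\leq j\leq N$. Since $r_j\leq m^{-(j-k)/2}r_k$, for large $p$ we get
\begin{align*}
\sup_{s_{k+p}\leq s\leq t}|P_k(V_s-V_{s_{k+p}})|\leq|P_k|\sum_{j=k+p}^Nr_j\xi_j\leq Cm^{-p/4}\sqrt{h_k}\leq\sqrt{h_{k+1}}.
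\end{align*}
Let $n_j$ be the number of indices $k\leq j-p$ with $\xi_j>m^{(j-k)/4}$. Then $m^{n_j/4}\leq1+m^{(1-p)/4}\xi_j$. Conditioning successively, and taking $p$ large,
\begin{align*}
\Pb\Big(\sum_{j\leq N}n_j>\delta N\Big)\leq m^{-\delta N/4}\big(1+Cm^{-p/4}\big)^{N+1}\leq Ce^{-cN}.
\end{align*}
Outside the exceptional sets we have discarded at most $7\delta N+C$ indices. This proves \eqref{eq:LD}.

\textbf{Step 3:} Let $\mathcal R:=B_{h_Nr_N}\times B_{r_N}\subset\R^{2n}$. We claim that for all $t$ and $y$,
\begin{align}\label{eq:box}
\Pb\big(\mathcal A_t\cap\{Z_t\in y+\mathcal R\}\big)\leq Cr_N^{-\gamma}|\mathcal R|.
\end{align}
Suppose that $Z_t\in y+\mathcal R$ and $k$ is good. By (iii), $\|Z_t-Y_{s_{k+1}}\|_{I_k}\leq2(H+1)$. Also $\|Z_t-y\|_{I_k}\leq Cr_N/r_k\leq Cm^{-p/2}\leq1$, if $p$ is large. So the event
\begin{align*}
\mathcal E_k:=\big\{\tau_{I_k}\geq s_{k+1},\ \|Y_{s_{k+1}}-y\|_{I_k}\leq2H+3\big\}
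\end{align*}
occurs. For $k$ satisfying the deterministic condition (ii), $\mathcal E_k$ belongs to $\cF_{s_{k+1}}$, and $\Pb(\mathcal E_k|\cF_{s_k})\leq C_1m^{-2n}\leq1$ by Lemma \ref{lem:spread}(1). Summing over the possible sets of good indices, the left side of \eqref{eq:box} is at most
\begin{align*}
2^N(C_1m^{-2n})^{(1-8\delta)N}\leq m^{-2nN+17n\delta N}.
\end{align*}
On the other hand, $|\mathcal R|=c\,m^{-nN(1+2/\s)}\geq c\,m^{-2nN-n\delta N}$ by \eqref{eq:sigma}. Since $m^{18n\delta N}\leq r_N^{-36n\delta}\leq r_N^{-\gamma}$, we obtain \eqref{eq:box}.

\textbf{Step 4:} We may assume that $\rho$ is small. Let $N$ be the least integer with $2r_N\leq\rho$. If $(t,Z_t)\in E$, then every $y\in Z_t+\mathcal R$ satisfies $(t,y)\in E^\rho$ and $Z_t\in y+\mathcal R$. Integrating \eqref{eq:box} over $(t,y)\in E^\rho$ and using \eqref{eq:LD}, we get $\mu(E)\leq Cr_N^{-\gamma}|E^\rho|+Ce^{-cN}$, which is the desired bound.
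\end{proof}

From now on we fix
\begin{align*}
\s_0:=\s(n,1/16)\qquad\text{and assume that}\qquad\s\in[\s_0,2).
\end{align*}

\section{Alexandroff-Bakelman-Pucci type of estimate}\label{sec:abp}

We cannot expect $\mu$ to be uniformly integrable. We show that it becomes so after averaging in $v$ at the scale where jumps occur at a rate comparable to one.

\begin{theorem}\label{thm:abp}
Let $r:=\sqrt{2-\s}/8$. For every $\e>0$ there is $\e_1>0$, depending only on $\e,n,\lambda,\Lambda,\beta$, such that for every admissible process and every open set $U\subset(0,1)\times B_4\times B_4$ with $|U|\leq\e_1$,
\begin{align*}
\E\int_0^1r^{-n}\big|\{w\in B_{2r}:(t,X_t,V_t+w)\in U\}\big|\,dt\leq\e.
\end{align*}
\end{theorem}

We treat high and low frequencies in $x$ separately. The second of the next two lemmas is needed only to make $\e_1$ independent of $\s$.

\subsection{Velocity Averages}

\begin{lemma}\label{lem:avg}
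Let $\kappa\geq1$. Let $\varphi(t,x)$ be continuous, with $\|\varphi\|_\infty\leq1$, $\|\varphi\|_{L^2(\R^{1+n})}\leq1$, and Fourier transform in $x$ supported in $\{\kappa/2\leq|\xi|\leq2\kappa\}$. Let $\eta(v)$ be Lipschitz with $|\eta|\leq\chi_{B_7}$. Then
\begin{align*}
\Big|\int\varphi(t,x)\eta(v)\,d\mu\Big|\leq C(1+\Lip\eta)\kappa^{-c}.
\end{align*}
\end{lemma}

\begin{proof}
Let $h:=\kappa^{-3/4}$ and
\begin{align*}
G(t,x,v):=\frac1h\int_0^h\varphi(t+s,x+sv)ds.
\end{align*}
By Bernstein's inequality, $|D_x\varphi|\leq C\kappa$. By \eqref{eq:increments}, for $s\leq h$ we have $\E|V_{t+s}-V_t|\leq Ch^{1/2}$ and $\E|X_{t+s}-X_t-sV_t|\leq Ch^{3/2}$. Shifting time by $s$ and averaging over $s\in(0,h)$,
\begin{align*}
\Big|\int\varphi\eta\,d\mu-\int G\eta\,d\mu\Big|\leq C\big(h+\kappa h^{3/2}+h^{1/2}\Lip\eta\big)\leq C(1+\Lip\eta)\kappa^{-1/8}.
\end{align*}
In the Fourier variables $(\omega,\xi)$ dual to $(t,x)$, the function $G$ is obtained from $\varphi$ by a multiplier bounded by $\min(1,2/(h|\omega+\xi\cdot v|))$. The integral of its square over $v\in B_8$ is at most $C/(h|\xi|)$. By Plancherel's identity,
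\begin{align*}
\int_{|v|<8}G^2\,dt\,dx\,dv\leq C\kappa^{-1/4}.
\end{align*}
Let $E:=\{0<t<1,\ |v|<7,\ |G|>\kappa^{-1/16}\}$ and $\rho:=c\kappa^{-17/16}$. As $G$ is $C\kappa$-Lipschitz in $(x,v)$, we have $|G|>\kappa^{-1/16}/2$ on $E^\rho$. Thus $|E^\rho|\leq C\kappa^{-1/8}$. Theorem \ref{thm:dim} with $\gamma=1/16$ gives
\begin{align*}
\mu(E)\leq C\kappa^{17/256-1/8}+C\rho^c\leq C\kappa^{-c}.
\end{align*}
Finally, $\int|G\eta|d\mu\leq\kappa^{-1/16}+\mu(E)$.
\end{proof}

\subsection{Entropy for Orders Close to Two}

The next lemma is a version, stable under rare jumps, of the second order estimate, for which see \cite{LMMNSZ,HZ}. We give a self-contained proof by a Cram\'er-Rao type argument. The use of conditional covariances to control entropy is in the spirit of \cite{EMZ}.

\begin{lemma}\label{lem:entropy}
Let $\theta\in(0,1/4)$ satisfy $(2-\s)\log^2(1/\theta)\leq1$. Let $F:(0,1)\times\R^{2n}\to[0,1]$ be Borel and Lipschitz in $(x,v)$, with $\|F\|_{L^1}\leq1/2$. Then
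\begin{align*}
\int F\,d\mu\leq\frac C{\log(1/\|F\|_{L^1})}+C\sqrt\theta\,\Lip_{x,v}F+\frac C{\log(1/\theta)}.
\end{align*}
\end{lemma}

\begin{proof}
\textbf{Step 1:} We remove the large jumps. Fix $t\in(0,1)$ and, for $s\leq t$, let
\begin{align*}
\kappa_s:=t-s+\theta,\qquad D_s:=\diag(\kappa_s^{-3/2}\Id,\kappa_s^{-1/2}\Id),\qquad\eta_s:=(2-\s)\log(1/\theta)+\kappa_s^{1/2}.
\end{align*}
Then $|D_sA_u|\leq C\kappa_s^{-1/2}$ for $u\in[s,t]$, and $\int_0^t\eta_s\kappa_s^{-1}ds\leq C$. Define $\bar Y:=Y^0+Y^1+Y^2$ by
\begin{align*}
Y^0_s:=\int_0^s\!\!\int_{|w|\leq\theta}A_uw\,\widetilde{\mathcal N}(du,dw),\qquad
Y^1_s:=\int_0^s\!\!\int_{\theta<|w|\leq\sqrt{\kappa_u}}A_uw\,\widetilde{\mathcal N}(du,dw),\\
Y^2_s:=\int_0^sA_u\tilde b_udu,\qquad\tilde b_u:=b_u-\int_{|w|>\sqrt{\kappa_u}}wK_u\,dw.
\end{align*}
By \eqref{eq:moments}, $|\tilde b_u|\leq C(1+(2-\s)\kappa_u^{-1/2})$. We have $\bar Y_t=Z_t$ unless a jump larger than $\sqrt{\kappa_u}$ occurs at some time $u\leq t$. This has probability at most $C(2-\s)\log(1/\theta)\leq C/\log(1/\theta)$.

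Let $G$ be a centered Gaussian vector with covariance $\Gamma:=\diag(\theta^3\Id,\theta\Id)$, independent of everything else. Let $p_t$ be the density of $Z':=\bar Y_t+G$. We will prove that
\begin{align}\label{eq:ent}
\int_0^1\!\!\int p_t\log p_t\,dy\,dt\leq C.
\end{align}
Since $\E|Z'|^2\leq C$, the same bound then holds with $\log^+$ in place of $\log$. It follows that $\iint Fp_t\leq B\|F\|_{L^1}+C/\log B$ for every $B>1$. Taking $B=\|F\|_{L^1}^{-1/2}$ and using $\E|G|\leq C\sqrt\theta$ gives the lemma.

\textbf{Step 2:} We study the conditional covariance. Let $a_s:=\int_{|w|\leq\theta}w\otimes wK_s\,dw$. Since $\theta^{2-\s}\geq c$, we have $c\,\Id\leq a_s\leq C\,\Id$. Define
\begin{align*}
M_s:=\E\Big[\int_0^tA_ua_uA_u^Tdu\ \Big|\ \cF_s\Big],\qquad\Sigma_s:=\Gamma+M_s-\int_0^sA_ua_uA_u^Tdu.
\end{align*}
Then $\Sigma_t=\Gamma$ and $c\,\Id\leq D_s\Sigma_sD_s\leq C\,\Id$. With the Frobenius norm, let
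\begin{align*}
T:=\E\int_0^t\tr(\Sigma_s^{-1}A_sa_sA_s^T)ds,\qquad\mathcal G(t):=\E\Big|\int_0^tD_s\,dM_s\,D_s\Big|^2.
\end{align*}
It\^o's formula for $\log\det\Sigma_s$ gives
\begin{align}\label{eq:logdet}
\log\det\Gamma-\E\log\det\Sigma_0\geq-T-C\mathcal G(t).
\end{align}

We claim that $\int_0^1\mathcal G(t)dt\leq C$. Let $u_i:=i\theta$ and $\xi_i(u):=\E[a_u|\cF_{u_{i+1}}]-\E[a_u|\cF_{u_i}]$. This function does not depend on $t$ and vanishes for $u\leq u_i$. The entries of $D_s$ change by a bounded factor between $u_i$ and $u_{i+1}\wedge t$, so
\begin{align*}
\mathcal G(t)\leq C\sum_{u_i<t}\E\big|D_{u_i}(M_{u_{i+1}}-M_{u_i})D_{u_i}\big|^2\leq C\sum_{u_i<t}\E\Big(\frac1{t-u_i}\int_{u_i}^t|\xi_i(u)|du\Big)^2.
\end{align*}
By Hardy's inequality and the orthogonality of martingale increments,
\begin{align*}
\int_0^1\mathcal G(t)dt\leq C\int_0^1\sum_i\E|\xi_i(u)|^2du\leq C\int_0^1\E|a_u|^2du\leq C.
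\end{align*}

\textbf{Step 3:} We bound the entropy. Let $N_s:=\int_0^s\Sigma_{u-}^{-1}dY_u^0$. For $y\in\R^{2n}$, consider the martingale $\int_0^s(y-\bar Y_{u-})\cdot dN_u$. Denote by $\ell(y)$, $q_1(y)$ and $q_2(y)$ its value, its quadratic variation and its predictable quadratic variation at time $t$. These are random polynomials in $y$. Put $\Psi:=\ell-q_1/6-q_2/3$.

For all real $x$ we have $e^{x-x^2/6}\leq1+x+x^2/3$, an inequality from \cite{De}. Indeed, the difference of the logarithms of the two sides vanishes at zero and has derivative $x^3/(9+9x+3x^2)$. By It\^o's formula it follows that $\E e^{\Psi(y)}\leq1$ for each $y$. Integrating first in $G$,
\begin{align*}
\E\big[e^{\Psi(Z')}p_t(Z')/\gamma_\Gamma(G)\big]=\int\E\big[e^{\Psi(y)}\big]p_t(y)dy\leq1.
\end{align*}
By Jensen's inequality,
\begin{align}\label{eq:jensen}
\int p_t\log p_t\leq-\tfrac12\log\det\Gamma-\E\Psi(Z').
\end{align}

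We now estimate the three terms of $\E\Psi(Z')$. The martingales $Y^1$ and $N$ are orthogonal, so
\begin{align*}
\E\ell(Z')=\E[\bar Y_t\cdot N_t]=T+\E\int_0^tN_s\cdot A_s\tilde b_s\,ds.
\end{align*}
For $u\leq s$ we have $|D_s^{-1}\Sigma_{u-}^{-1}A_u|\leq C\kappa_s^{1/2}\kappa_u^{-1}$, and hence $\E|D_s^{-1}N_s|^2\leq C$. The last integral is therefore at most $C\int_0^t\eta_s\kappa_s^{-1}ds\leq C$ in absolute value.

Next, $Y^0$ and $Y^1$ are orthogonal. By \eqref{eq:K1}, the conditional covariance of $D_s(Y^1_t-Y^1_s)$ is at most $C\eta_s$. Also $|D_s(Y_t^2-Y^2_s)|\leq C\eta_s$. Hence, at every stopping time $s\leq t$,
\begin{align}\label{eq:cov}
\big|D_s\big(\E[(Z'-\bar Y_s)\otimes(Z'-\bar Y_s)\,|\,\cF_s]-\Sigma_s\big)D_s\big|\leq C\eta_s.
\end{align}
This gives $\E q_2(Z')\leq T+C\int_0^t\eta_s\kappa_s^{-1}ds\leq T+C$.

Finally, $q_1(Z')=\sum_s((Z'-\bar Y_{s-})\cdot\Delta N_s)^2$. At a jump time of $N$ we have $|D_s\Delta\bar Y_s|=|D_s\Delta Y_s^0|\leq C\theta\kappa_s^{-1/2}\leq C\eta_s$. So \eqref{eq:cov} holds there with $\bar Y_{s-}$ in place of $\bar Y_s$. Using $\Sigma_s=\Sigma_{s-}+\Delta M_s$,
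\begin{align*}
\E q_1(Z')&\leq T+C\,\E\sum_s|D_s\Delta Y^0_s|^2\big(\eta_s+|D_s\Delta M_sD_s|\big)\\
&\leq T+C+C\,\E\sum_s|D_s\Delta Y^0_s|^4+C\mathcal G(t)\leq T+C+C\mathcal G(t).
\end{align*}

Altogether $\E\Psi(Z')\geq T/2-C-C\mathcal G(t)$. With \eqref{eq:logdet} and \eqref{eq:jensen},
\begin{align*}
\int p_t\log p_t\leq-\tfrac12\E\log\det\Sigma_0+C+C\mathcal G(t)\leq2n\log(1/t)+C+C\mathcal G(t).
\end{align*}
Integrating in $t$ gives \eqref{eq:ent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abp}]
Fix a Lipschitz function $\chi_{B_2}\leq\eta\leq\chi_{B_3}$, and write
\begin{align*}
f^r(t,x,v):=r^{-n}\int f(t,x,w)\,\eta\Big(\frac{w-v}r\Big)dw.
\end{align*}
By monotone convergence, it suffices to bound $\int f^rd\mu$ for continuous $0\leq f\leq1$ compactly supported in $U$. Let $f=S_Jf+\sum_{j>J}\Delta_jf$ be a Littlewood-Paley decomposition in $x$, which converges uniformly. We apply Lemma \ref{lem:avg} to $\Delta_jf(\cdot,\cdot,w)$ for each $w\in B_4$, and sum over $j$. With a universal $c_0>0$,
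\begin{align}\label{eq:split}
\int f^rd\mu\leq\int|(S_Jf)^r|d\mu+Cr^{-n-1}2^{-c_0J}.
\end{align}
The function $(S_Jf)^r$ is bounded by $C$. Its $L^1$ norm is at most $C|U|$, and its Lipschitz constant in $(x,v)$ is at most $C(2^J+r^{-1})$.

Let $B:=1+(n+2)/c_0$. Choose $J$ with $r^{-B}\leq2^J<2r^{-B}$, and let $\theta:=r^{2B+2}$. If $\s$ is close to two, then $(2-\s)\log^2(1/\theta)\leq1$. For small $|U|$, Lemma \ref{lem:entropy} and \eqref{eq:split} then give
\begin{align*}
\int f^rd\mu\leq\frac C{\log(1/|U|)}+Cr+\frac C{\log(1/r)}.
\end{align*}
This proves the theorem when $r\leq r_0$, for some $r_0>0$ depending on $\e$ and universal constants.

If $r>r_0$, choose instead $J$, depending on $\e$ and $r_0$, so that the last term in \eqref{eq:split} is at most $\e/2$. The first term is at most $\int_0^1\|(S_Jf)^r(t)\|_\infty dt\leq C2^{nJ}r_0^{-n}|U|$, which is less than $\e/2$ for small $|U|$.
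\end{proof}

\section{Point Estimate}\label{sec:PE}

Let $D:=(-3,-2)\times B_1\times B_1$.

\begin{theorem}[Point Estimate]\label{thm:PE}
Let $\s\in[\s_0,2)$, where $\s_0<2$ depends only on $n$. Suppose that $u\geq0$ satisfies
\begin{align*}
u_t+v\cdot D_xu-\cM^-u\geq-f\quad\text{in }C_{100}.
\end{align*}
Then, for every $s>0$,
\begin{align*}
|\{u>s\}\cap D|\leq C\Big(\inf_{C_1}u+\|f^+\|_\infty\Big)^\e s^{-\e},
\end{align*}
where $C$ and $\e>0$ depend only on $n,\lambda,\Lambda,\beta$.
\end{theorem}

With Theorem \ref{thm:abp} in hand, the proof follows the scheme of Krylov and Safonov, as adapted to non-local equations in \cite{CD,SS} and to kinetic cylinders in \cite{IS}.

\textbf{Step 1:} We pass from information in measure to a pointwise bound.

\begin{lemma}[Base Configuration]\label{lem:base}
There are universal $\e_2\in(0,1/2)$ and $c_1>0$ such that, if $u\geq0$ is a super solution in $Q_1$ and $|\{u<1\}\cap Q_1|\leq\e_2|Q_1|$, then $u\geq c_1$ in $Q_{1/4}$.
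\end{lemma}

\begin{proof}
Fix $z_0\in Q_{1/4}$ and $\e>0$, and take $\zeta$ from Lemma \ref{lem:rep} with $\mathcal O=\bar Q_{1/2}$. Let $\tau_0$ be the exit time of $\zeta$ from $Q_{1/2}$. By \eqref{eq:increments}, there is a universal $S\in(0,1)$ with $\Pb(\tau_0\leq S)\leq1/4$. Let $r:=\sqrt{2-\s}/8$. Let $\tau_1$ be the first time at which $V$ makes a jump $w\in B_{2r}\sm B_r$ that takes $\zeta$ into $\{u\geq1\}$, and let $\tau:=\tau_0\wedge\tau_1\wedge S$. Then
\begin{align*}
u(z_0)+\e\geq\pi:=\Pb(\tau=\tau_1).
\end{align*}
If $\pi\geq1/4$ we are done. Otherwise $\E\tau\geq S/2$.

Let $U$ be the set of $(s,x,v)$ such that $0<s<1$ and $z_0\circ(-s,-x,v)\in\{u<1\}\cap Q_1$. It is an open subset of $(0,1)\times B_4\times B_4$ of measure at most $\e_2|Q_1|$. We have $(2-\s)r^{-\s}\geq c$. So the compensation formula and \eqref{eq:K2} give
\begin{align*}
\pi\geq c\,\E\int_0^\tau\Big(\lambda-r^{-n}\big|\{w\in B_{2r}:(s,X_s,V_s+w)\in U\}\big|\Big)ds.
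\end{align*}
By Theorem \ref{thm:abp}, the right side is at least $c\lambda S/4$ if $\e_2$ is small. We conclude by letting $\e\to0$.
\end{proof}

\textbf{Step 2:} We propagate lower bounds forward in time.

\begin{lemma}[Special Function]\label{lem:barrier}
Let $g(v):=\sqrt2-\sqrt{1+|v|^2}$ and $\psi:=(g^+)^3$. For every $B\geq0$ there is $C_B$, depending only on $B$ and universal constants, such that $\cM^-\psi-B|D\psi|\geq-C_B\psi$ in $\R^n$.
\end{lemma}

\begin{proof}
Where $g\leq0$, the function $\psi$ attains its minimum and the inequality is clear. Where $g\geq g_1>0$, it holds with a constant depending on $g_1$, since $\cM^-\psi$ and $D\psi$ are bounded. It remains to consider points where $0<g<g_1$, with $g_1$ small. There $|Dg|\geq1/2$. Write $\Delta:=g(v+w)-g(v)$ and $g=g(v)$. Then
\begin{align*}
\delta\psi(v;w)=\big[((g+\Delta)^+)^3-g^3-3g^2\Delta\big]+3g^2\,\delta g(v;w).
\end{align*}
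The bracket is non-negative by convexity. For $|w|\leq g/2$ it is at least $2g\Delta^2\geq g(Dg\cdot w)^2-2g|w|^4$. Also $|\delta g|\leq2\min(|w|^2,|w|)$. By \eqref{eq:moments},
\begin{align*}
\cM^-\psi-B|D\psi|\geq cg^{3-\s}-C(1+B)g^2.
\end{align*}
This is positive for small $g_1$, because $3-\s\leq3/2$.
\end{proof}

\begin{corollary}\label{cor:tube}
Let $\gamma:[0,S]\to\R^n$ be Lipschitz with $\gamma(0)=0$, let $\bar\zeta_s:=z_0\circ(-s,-\int_0^s\gamma,\gamma(s))$, and let $\rho\in(0,1)$. Let $u\geq0$ be a super solution in a cylinder whose interior contains $\bar\zeta_s+(\{0\}\times\bar B_\rho)$ for all $s\in[0,S]$. If $u\geq1$ on $\bar\zeta_S+(\{0\}\times\bar B_\rho)$, then $u(z_0)\geq c$. Here $c>0$ depends only on $\rho$, on upper bounds for $S$ and $\Lip\gamma$, and on universal constants.
\end{corollary}

\begin{proof}
Let $\rho':=\rho/(1+S)$. By Lemma \ref{lem:barrier} and scaling, $e^{Cs}\psi((V_s-\gamma(s))/\rho')$ is a submartingale for every admissible process, with $C$ depending on $\rho'$ and $\Lip\gamma$. It vanishes when $|V_s-\gamma(s)|\geq\rho'$, and $\psi\leq\psi(0)$. By optional stopping, $|V_s-\gamma(s)|<\rho'$ on all of $[0,S]$ with probability at least $e^{-CS}$. On this event $|\zeta_s-\bar\zeta_s|\leq\rho$ on $[0,S]$. The claim follows from Lemma \ref{lem:rep}.
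\end{proof}

Any point $z_0$ can be joined to any point $z_1$ with $t_1<t_0$ by such a curve. One takes for $v_0+\gamma$ the quadratic polynomial on $[0,t_0-t_1]$ with end values $v_0,v_1$ and integral $x_0-x_1$. We use this together with Lemma \ref{lem:base} in two situations. Call $Q=Q_r(z)$ \emph{dense} for a set $E$ if $|E\cap Q|\geq(1-\e_2)|Q|$. For an integer $m\geq1$, define the stack
\begin{align*}
Q^m:=z\circ\delta_r\big((1,1+2m)\times B_{2m+3}\times B_1\big).
\end{align*}
\begin{enumerate}
\item[(a)] There are $R,M>1$, depending on $m$ and universal constants, with the following property. If $r\leq1$, $u\geq0$ is a super solution in $Q_{Rr}(z)$, and $Q=Q_r(z)$ is dense for $\{u>Ms\}$, then $u>s$ in $Q^m$.
\item[(b)] Let $D_*:=(-\frac72,-\frac32)\times B_2\times B_2$. For each $r_*\in(0,1/4)$ there is $M_0$, depending on $r_*$ and universal constants, with the following property. If $u\geq0$ is a super solution in $C_{100}$ and $\inf_{C_1}u<1$, then no $Q_{r_*}(z)$ with $z\in D_*$ is dense for $\{u>M_0\}$.
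\end{enumerate}
For (a), rescale and join each point of the stack to the center of $Q$. For (b), join to $z$ a point of $C_1$ with $t<0$ at which $u<1$. The curve stays in $\{|v|\leq14,\ |x|\leq50\}$.

\textbf{Step 3:} We conclude with a covering argument.

\begin{lemma}\label{lem:stack}
For any bounded family of cylinders $Q_i=Q_{r_i}(z_i)$, we have $|\bigcup Q_i|\leq\frac{m+1}m|\bigcup Q_i^m|$.
\end{lemma}

\begin{proof}
Let $(a_i-h_i,a_i)$ be the time interval of $Q_i$. If a line $t\mapsto(t,x+tv,v)$ meets $Q_i$, then it lies in $Q_i^m$ for $t\in(a_i,a_i+mh_i)$. Let $(a,b)$ be a connected component of the union of these last intervals. The intervals $(a_i-h_i,a_i)$ that correspond to it are contained in $(a-(b-a)/m,b)$. This proves the inequality on each line, and we integrate in $(x,v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PE}]
After adding $\|f^+\|_\infty(t+100^2)$ to $u$ and dividing by a constant, we may assume that $f=0$ and $\inf_{C_1}u<1$. Let $c_2\in(0,1)$ be the constant in Vitali's lemma, so that a bounded family of cylinders has a disjoint subfamily whose union has at least $c_2$ times the measure of the whole union. Fix $m$ with $\vartheta:=(1-c_2\e_2)\frac{m+1}m<1$, and take $R,M$ from (a).

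There is $B=B(m)$ such that $Q_r(z)$ and its stack lie within Euclidean distance $Br$ of $z$, whenever $z\in D_*$ and $r\leq1$. Let
\begin{align*}
r_k:=\min\big(r_*,(2\vartheta^k|D_*|/|Q_1|)^{1/d}\big),\qquad D_k:=\Big\{z:\operatorname{dist}(z,D)<B\sum_{j\geq k}r_j\Big\}.
\end{align*}
We fix a universal $r_*$ so small that $D_0\subset D_*$ and $Q_{Rr_*}(z)\subset C_{100}$ for $z\in D_*$. Let $M_0$ be given by (b), and let $E_k:=\{u>M_0M^k\}$. We prove by induction that
\begin{align*}
|E_k\cap D_k|\leq\vartheta^k|D_*|,
\end{align*}
which implies the theorem. The case $k=0$ is clear.

Let $z\in E_{k+1}\cap D_{k+1}$. Small cylinders $Q_r(z)$ are contained in the open set $E_{k+1}$. On the other hand, $Q_{r_k}(z)\subset D_k$ is not dense for $E_{k+1}$. This follows from (b) if $r_k=r_*$, and from the induction hypothesis otherwise. So there is a radius $r<r_k$ for which $E_{k+1}$ has density exactly $1-\e_2$ in $Q_r(z)$. By (a), the stack of this cylinder lies in $E_k\cap D_k$.

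Let $G$ be the union of these cylinders over all $z\in E_{k+1}\cap D_{k+1}$. By Vitali's lemma, $|G\sm E_{k+1}|\geq c_2\e_2|G|$. With Lemma \ref{lem:stack},
\begin{align*}
|E_{k+1}\cap D_{k+1}|\leq(1-c_2\e_2)|G|\leq\vartheta|E_k\cap D_k|.
\end{align*}
This completes the induction.
\end{proof}

\section{Regularity results}\label{sec:reg}

H\"older norms in this section refer to the Euclidean distance.

\begin{theorem}[H\"older Estimate]\label{thm:holder}
Let $\s\in[\s_0,2)$, where $\s_0<2$ depends only on $n$. Suppose that
\begin{align*}
u_t+v\cdot D_xu-\cM^+u&\leq\|f\|_\infty\quad\text{in }C_1,\\
u_t+v\cdot D_xu-\cM^-u&\geq-\|f\|_\infty\quad\text{in }C_1.
\end{align*}
Then there are $\alpha\in(0,1)$ and $C>0$, depending only on $n,\lambda,\Lambda,\beta$, such that
\begin{align*}
\|u\|_{C^\alpha(C_{1/2})}\leq C\big(\|u\|_\infty+\|f\|_\infty\big).
\end{align*}
\end{theorem}

\begin{proof}
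Fix $z_0\in C_{1/2}$ and let $R:=200$. The function $u(z_0\circ\delta_{1/800}\,\cdot)$ satisfies the inequalities in $C_R$. After an affine change of its values, we obtain $\tilde u$ with $0\leq\tilde u\leq1$ and right-hand side at most $\e_0$, a small constant to be fixed. We construct a non-decreasing sequence $a_k$ and a non-increasing sequence $b_k$ such that
\begin{align*}
a_k\leq\tilde u\leq b_k\quad\text{in }C_{R^{1-k}},\qquad b_k-a_k=R^{-\alpha k},
\end{align*}
starting from $a_0=0$ and $b_0=1$.

Given the sequences up to $k$, let $U(z):=R^{\alpha k}(\tilde u(\delta_{R^{-k}}z)-a_k)$. Then $0\leq U\leq1$ in $C_R$. The previous steps give $1-|v|^\alpha\leq U\leq|v|^\alpha$ when $|v|\geq R$ and $(t,x)$ lies in the projection of $C_R$. Replacing $U$ by $1-U$ if necessary, we may assume that $|\{U\geq1/2\}\cap D|\geq|D|/2$. By \eqref{eq:K1}, in $C_{100}$ we have
\begin{align*}
\cM^+U^-\leq\sup_{K\in\cK}\int_{|w|\geq100}\big((2|w|)^\alpha-1\big)K\,dw\leq C\alpha.
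\end{align*}
Hence $\cT U^+-\cM^-U^+\geq-\e_0-C\alpha$ there. If $\e_0$ and $\alpha$ are small, Theorem \ref{thm:PE} with $s=1/4$ gives $U\geq c$ in $C_1$. For $\alpha$ so small that $1-c\leq R^{-\alpha}$, this yields $a_{k+1}$ and $b_{k+1}$.

Thus the oscillation of $u$ on $C_r(z_0)$ is at most $Cr^\alpha(\|u\|_\infty+\|f\|_\infty)$ for small $r$. A point $z$ with $t\leq t_0$ and $|z-z_0|\leq1$ lies in $C_r(z_0)$ for some $r\leq C|z-z_0|^{1/3}$. The estimate follows with exponent $\alpha/3$.
\end{proof}

If $\beta=0$, the class of equations is invariant under all dilations. Theorem \ref{thm:holder} then shows that bounded solutions in $(-\infty,0]\times\R^{2n}$ with $f=0$ are constant. For translation invariant equations we also gain a derivative, with no smoothness of the kernels.

\begin{corollary}
Let $\s\in[\s_0,2)$ and $I=\inf_i\sup_jL_{ij}$, where the operators $L_{ij}\in\cL$ do not depend on $z$. If $u_t+v\cdot D_xu=Iu$ in $(-1,0]\times\R^{2n}$, then for universal $\alpha$ and $C$,
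\begin{align*}
\|D_xu\|_{C^\alpha(C_{1/2})}+\|D_vu\|_{C^\alpha(C_{1/2})}\leq C\|u\|_\infty.
\end{align*}
\end{corollary}

\begin{proof}
For a unit vector $e$, let $T_hz$ be either $(t,x+he,v)$ or $(t,x+the,v+he)$. Then $u\circ T_h$ solves the same equation. So the quotients $(u\circ T_h-u)/|h|^\kappa$ satisfy the hypotheses of Theorem \ref{thm:holder} with $f=0$. By Galilean invariance, that theorem bounds their $C^\alpha(\R^{2n})$ norm at each time by their supremum on a slightly longer time interval. We may assume that $1/\alpha$ is not an integer. By \cite[Lemma 5.6]{CC}, applied along the orbits of $T_h$, a bound uniform in $h$ for the exponent $\kappa$ then gives one for $\min(\kappa+\alpha,1)$. Starting from $\kappa=\alpha$, we reach $\kappa=1$ in finitely many steps. One more application of Theorem \ref{thm:holder} bounds $e\cdot D_xu$ and $te\cdot D_xu+e\cdot D_vu$ in $C^\alpha(C_{1/2})$.
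\end{proof}

\end{document}
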